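\documentclass[10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem*{ucorollary}{Corollary}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Y}{\mathcal Y}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\QF}{\mathcal Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\Ct}{{\mathrm C_2}}
\newcommand{\df}{\partial^{\mathrm f}}
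\newcommand{\Bod}{\mathrm{Bod}}
\newcommand{\Gra}{\mathrm{Gra}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\SC}{\mathrm{SC}}
\newcommand{\B}{\mathrm B}
\DeclareMathOperator*{\colim}{colim}

\title{Stable moduli spaces of even-dimensional handlebodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
We determine the stable homology of the diffeomorphism groups of the handlebodies $\natural^g(S^n\times D^n)$ for $n\geq4$, and more generally that of the Torelli groups of all $2n$-dimensional handlebodies of index $n$. The answer differs in kind from the theorems of Madsen--Weiss, Galatius--Randal-Williams and Botvinnik--Perlmutter: the stable rational cohomology is freely generated by connected graphs, subject to no cocycle condition, and it grows faster than exponentially.

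The proof rests on a geometric counterpart of the weight theorem of Hebestreit and Steimle. It trades handles of index $n$ for handles of index $0$ in the presence of a map of chain level intersection forms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The homology of a diffeomorphism group often becomes computable once the manifold has been stabilised. For connected sums of copies of $S^n\times S^n$ it becomes that of the infinite loop space of a Thom spectrum, by the theorems of Madsen and Weiss \cite{MW} and of Galatius and Randal-Williams \cite{GRW14,GRW17}. Botvinnik and Perlmutter \cite{BP} found a version in which most of the boundary is allowed to move: for $n\geq 4$ there is a homology equivalence
\[\colim_g \B\Diff(\natural^g(S^n\times D^{n+1}),D^{2n})\longrightarrow \Omega^\infty_0\Sigma^\infty_+\B\mathrm O(2n+1)\langle n\rangle .\]
Lobo Fernandes \cite{Lobo} has extended this to a large class of odd-dimensional triads. In these results the stable rational cohomology comes from tautological classes, which are obtained by integrating characteristic classes along the fibres.

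The subject of this paper is the even-dimensional problem, whose basic case is
\[V_g=\natural^g(S^n\times D^n).\]
We write $\Diff(V_g)$ for the group of diffeomorphisms fixing a disc in the boundary. To our knowledge its stable homology has not been determined before. What is new in even dimensions is that the cores of the handles have complementary dimensions, so that a handlebody has an intersection form. The form of $V_g$ is zero. This is a condition on pairs of points, and no tangential structure records it.

\subsection{Graph classes}

Let $n\geq4$. By a \emph{labelled graph} we mean a finite graph without loops or multiple edges, each vertex of which carries a monomial in the Pontryagin classes $p_i$ with $n/4<i<n$. Its \emph{degree} is $2n-1$ times the number of edges plus the degrees of the labels. It is \emph{even} if all its automorphisms permute the edges evenly. The single vertex with label $1$ is called \emph{trivial}.

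\begin{introthm}\label{A}
For $n\geq 4$ the ring $H^*(\colim_g\B\Diff(V_g);\Q)$ is the free graded commutative algebra on the isomorphism classes of non-trivial connected even labelled graphs.
\end{introthm}

The graphs with one vertex account for the tautological classes. The first new class is the single edge, in degree $2n-1$. Graphs are familiar from Kontsevich's characteristic classes \cite{Kon}, from the work of Berglund and Madsen on block diffeomorphisms \cite{BM}, and from that of Kupers and Randal-Williams on Torelli groups \cite{KRW}. There they come with a differential or with contraction relations. In Theorem \ref{A} there are neither, and so the cohomology can be counted.

\begin{ucorollary}
The Betti numbers $b_q$ of $\colim_g\B\Diff(V_g)$ satisfy $\limsup b_q^{1/q}=\infty$. In particular this space does not have the rational homology of $\Omega^\infty_0$ of any spectrum whose Betti numbers grow polynomially.
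\end{ucorollary}

\subsection{Handlebodies and intersection forms}

Theorem \ref{A} follows from an integral statement, which holds for every intersection form. Let $N_0$ be obtained from $D^{2n}$ by attaching $n$-handles, put $E=H_n(N_0)$, and let $\lambda$ be the intersection form, which may be degenerate. Let
\[\Tor(N_0\natural V_g)\subseteq\Diff(N_0\natural V_g)\]
be the subgroup preserving the projection $H_n(N_0\natural V_g)\to E$. For $N_0=D^{2n}$ it is all of $\Diff(V_g)$.

Regard $\lambda$ as a $\Ct$-equivariant cohomology class on $K(E,n)\wedge K(E,n)$, and let $\sigma$ be the sign representation. Form the pullback $A$ of
\[\B\SO(2n)\longrightarrow\Map(\B\Ct,K(\Z,2n))\longleftarrow K(E,n),\]
where the left map takes a bundle $\xi$ to the difference of Euler classes $e(\xi\otimes\sigma)-e(\R^{2n}\otimes\sigma)$, and the right map is the restriction of $\lambda$ to the diagonal. There is a canonical map $N_0\to A$. Let $B$ be its $n$-th Moore--Postnikov stage and $y\colon B\to K(E,n)$ the projection. Finally let
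\[K(\Z,2n-1)^{\binom k2}\longrightarrow\Gra_k\longrightarrow B^k\]
be the principal fibration classified by the classes $\lambda(y_i,y_j)$, $i<j$. Thus $\Gra_k$ is a space of decorations of the complete graph on $k$ vertices. It has a natural $\Sigma_k$-action, see Example \ref{discs}.

\begin{introthm}\label{B}
For $n\geq4$ and every $N_0$ as above, the spaces
\[\colim_g\B\Tor(N_0\natural V_g)\qquad\text{and}\qquad\colim_k\,(\Gra_k)_{\mathrm h\Sigma_k}\]
become equivalent after localisation at integral homology. In particular their cohomology rings agree, with arbitrary coefficients.
\end{introthm}

Below degree $2n-1$ the right hand side has the homology of $\Omega_0^\infty\Sigma^\infty_+B$, so in this range a formula of Botvinnik--Perlmutter type survives. Both theorems concern the limit $g\to\infty$. We do not prove a stability range for finite $g$.

\subsection{Parametrised surgery on handlebodies}

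Hebestreit and Steimle \cite{HS} show that the Grothendieck--Witt space of a suitable Poincar\'e category is the group completion of the moduli space of forms concentrated in one degree. Their theorem contains the weight theorem in $K$-theory, where the choice of that degree does not matter. They obtain it by transporting parametrised surgery from manifolds to chain complexes. We go in the opposite direction. The right hand side of Theorem \ref{B} is a moduli space of disjoint unions of discs whose chain level intersection form is mapped to $(E,\lambda)$. So the theorem says that, with this structure in place, the index of the handles does not matter.

To make this precise, let $F$ be a structure on $2n$-manifolds that can be pulled back along embeddings. We consider $F$-manifolds with handles of index $n-1$ and $n$, and glue in a cube for every finite set of removable $n$-handles. This gives a semi-cubical space $\Y(F)$, and from it a space $\Y(F)^\flat$ which plays the role of a group completion. The manifolds with handles of index $n$ only, and of index $n-1$ only, give subobjects $\Y^\hi(F)$ and $\Y^\lo(F)$. Let $\D(F)$ be the stable moduli space of unions of discs with an $F$-structure.

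\begin{introthm}\label{C}
Let $F$ be the structure of Definition \ref{defF}, or a tangential structure $B\to\B\SO(2n)$ with $B$ $(n-1)$-connected and $\pi_nB$ finitely generated. Then the inclusions
\[\Y^\hi(F)^\flat\longrightarrow\Y(F)^\flat\longleftarrow\Y^\lo(F)^\flat\]
are equivalences, and scanning identifies these spaces with $\D(F)$ after localisation at integral homology.
\end{introthm}

The first assertion is proved by surgery. For tangential structures we deduce the second from theorems of Galatius and Randal-Williams in dimensions $2n-1$ and $2n$, which apply to $\Y^\hi$. On $\Y^\lo$, on the other hand, a map of intersection forms is approximated by a convergent tower built from tangential structures. Moving between the two ends proves Theorem \ref{C}. A separate stability argument identifies $\Y^\hi(F)^\flat$ with the left hand side of Theorem \ref{B}.

Several ingredients are adapted from earlier work. The semi-cubical spaces are a variant of the decomposition by Morse singularities in \cite{MW}. The use of many disjoint surgery data at once goes back to \cite{MW,GRW14}. We follow the formulation in \cite[Section 5]{HS}, including the observation that disjointness is a pairwise condition because forms are quadratic. The stability argument is modelled on \cite{GRW17}. The results of \cite{HS} guide the proof but are not used in it.

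\subsection{Organisation of the paper}

Section \ref{s2} lists the results we quote. Section \ref{s3} introduces the structure $F$. The surgery is carried out in Section \ref{s4}, stability is proved in Section \ref{s5}, and Section \ref{s6} makes the comparison with discs. Section \ref{s7} deduces the theorems above.

\subsection{Notations and conventions}

Throughout $n\geq4$. Manifolds are smooth, and a framed submanifold is one with a normal framing. Limits, colimits and fibres are meant in the homotopical sense. Homology is integral unless stated otherwise.

\section{Recollections on moduli spaces}\label{s2}

In this section we fix terminology and state the known results that enter the proof.

\subsection{Bodies and handlebodies}\label{bodies}

A \emph{body} is a compact oriented $2n$-manifold $N$ with a \emph{base disc} $D^{2n-1}\subset\partial N$. The rest of the boundary is the \emph{free boundary} $\df N$, and $\Diff(N)$ is the group of oriented diffeomorphisms fixing a neighbourhood of the base disc. Attaching an open collar to $\df N$ gives a manifold $N^\circ$ with boundary $\R^{2n-1}$. A morphism $N\to M$ is an oriented embedding $N^\circ\to M^\circ$ which is the identity on a fixed collar of the boundary. This defines an $\infty$-category $\Bod$. We point every body by a fixed interior point $*$ of that collar.

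A \emph{structure} is a presheaf of spaces on $\Bod$. A pointed map $\theta\colon B\to\B\SO(2n)$ gives a \emph{tangential structure}, where $\theta(N)$ is the space of pointed lifts of the Gauss map.

A \emph{handlebody} is a body obtained from $D^{2n}$ by attaching $n$-handles. We use the following results of Wall \cite{Wall}. Every $x\in H_n(N)$ is represented by an embedded sphere, whose normal bundle $\alpha(x)\in\pi_{n-1}\SO(n)$ depends only on $x$. The function $\alpha$ is determined by $\lambda$ and its values on a basis. Framed links of $(n-1)$-spheres in $S^{2n-1}$ are classified by their linking numbers and framings, that is, by the values of $\lambda$ and $\alpha$ on the handles attached along them. Call a homomorphism preserving $\lambda$ and $\alpha$ an \emph{isometry}; it need not be injective. Then every bijective isometry is induced by a diffeomorphism of bodies.

A body is \emph{short} if it is obtained from $D^{2n}$ by attaching handles of index $n-1$ and $n$. By Smale's theorem on minimal handle decompositions, this holds if and only if $N$ and $\partial N$ are simply connected, $\widetilde H_*(N)$ is concentrated in degrees $n-1$ and $n$, and $H_n(N)$ is free. So shortness is preserved by attaching an $n$-handle and by cutting along a properly embedded $n$-disc.

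\subsection{Cobordism categories}

Let $\theta\colon B\to\B\SO(2n)$ have $(n-1)$-connected source, and let $\theta'$ be its pullback to $\B\SO(2n-1)$. Let $\C$ be the category whose objects are $(n-2)$-connected $\theta'$-manifolds of dimension $2n-2$ with boundary the standard sphere, and whose morphisms are $(n-2)$-connected $\theta'$-cobordisms which are standard along this sphere.

\begin{theorem}[{\cite{GMTW}, \cite[Corollary 2.17, Theorems 3.1 and 4.1]{GRW14}}]\label{cobcat}
The Pontryagin--Thom map $|\C|\to\Omega^{\infty-1}\MT\theta'$ is an equivalence.
\end{theorem}

Only surgery below the middle dimension is involved here, which is available in odd dimensions. For a non-empty closed $(2n-1)$-dimensional $\theta$-manifold $P$, let $\mathcal N(P)$ be the moduli space of those $\theta$-nullbordisms whose map to $B$ is $n$-connected. Stabilise it by gluing on copies of $(P\times[0,1])\#(S^n\times S^n)$, with a $\theta$-structure that is standard on the new handles. This may change the $\theta$-structure on $P$.

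\begin{theorem}[{\cite[Theorem 1.5]{GRW17}}]\label{nullb}
If $\mathcal N(P)$ is non-empty, the Pontryagin--Thom map from its stabilisation to the space of paths from $\emptyset$ to $P$ in $\Omega^{\infty-1}\MT\theta$ is a homology equivalence.
\end{theorem}

If $\pi_nB$ is finitely generated, surgery shows that $\mathcal N(P)$ is empty only when this path space is. There is a fibre sequence of spectra
\begin{equation}\label{genauer}
\MT\theta\longrightarrow\Sigma^\infty_+B\longrightarrow\MT\theta',
\end{equation}
see \cite{GMTW}. The middle term receives the Pontryagin--Thom map of $\theta$-manifolds with free boundary, and the second map corresponds to passage to the boundary \cite{Gen}. We recall the formula in Section \ref{scan}.

\subsection{Configuration spaces and two towers}\label{conf}

For a body $M$ let $C_\infty(M)$ be the telescope of the space of finite subsets of $M^\circ$ under adding a point near the boundary. Let $\Gamma(M)$ be the space of compactly supported sections of the fibrewise one-point compactification of $TM^\circ$, with a fixed value on the boundary. Both are covariant in $M$. By McDuff \cite{McD}, scanning $C_\infty(M)\to\Gamma(M)$ is a homology equivalence for connected $M$. By Segal \cite{Seg}, the map $\Z\times\colim_k(B^k)_{\mathrm h\Sigma_k}\to\Omega^\infty\Sigma^\infty_+B$ is a homology equivalence for connected $B$.

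We also use two natural towers of spectra.
\begin{enumerate}
\item If $\Pi$ is the space of paths between two points of a simply connected pointed space $Z$, the cobar construction gives a tower under $\Sigma^\infty_+\Pi$ with layers $\Omega^j(\Sigma^\infty Z)^{\wedge j}$, $j\geq0$. It converges by the Eilenberg--Moore theorem, see \cite{Bou}.
\item If $L$ is a connected spectrum, the Goodwillie tower of $\Sigma^\infty\Omega^\infty L$ converges, and has layers $(L^{\wedge j})_{\mathrm h\Sigma_j}$, $j\geq1$, see \cite{AK}.
\end{enumerate}
In both cases the map to the $j$-th stage has $j$-connected fibre.

\section{Hermitian structures on bodies}\label{s3}

We now define a structure on all bodies which on handlebodies amounts to an isometry to $E$. We then study how it extends over $n$-handles.

\subsection{The intersection form}

For a pointed space $X$ let $\QF(X)$ be the spectrum of reduced integral Borel cochains of the $\Ct$-space $X\wedge X$, shifted so that $\pi_i\QF(X)=\widetilde H^{2n-i}_\Ct(X\wedge X)$. In the language of \cite{HS} this is a shift of the symmetric Poincar\'e structure, evaluated on the reduced chains of $X$. Restriction to the diagonal gives a fibre sequence
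\[\LL(X)\longrightarrow\QF(X)\xrightarrow{\ \delta\ }\Map_*(X,\QF(S^0)),\qquad \pi_i\LL(X)=\widetilde H^{2n-i}\big(((X\wedge X)/\Delta)/\Ct\big).\]
If $X$ is $(n-1)$-connected, then $\Omega^\infty\QF(X)$ is the discrete group of $(-1)^n$-symmetric forms on $H_n(X)$. Let $\varepsilon\colon\B\SO(2n)\to\Omega^\infty\QF(S^0)$ be given by $\xi\mapsto e(\xi\otimes\sigma)-e(\R^{2n}\otimes\sigma)$.

By an immersion of bodies we mean an oriented immersion $f\colon N^\circ\to M^\circ$ which is the identity on the collar and has no double points there. Its double point set is closed in $N^\circ\times N^\circ$ and misses the diagonal and the wedge. So its Thom class defines a point $u_f\in\Omega^\infty\LL(N)$.

\begin{lemma}\label{form}
There are points $q_N\in\Omega^\infty\QF(N)$, and identifications of $\delta q_N$ with the composite of the Gauss map and $\varepsilon$, natural in $N\in\Bod$. On a handlebody $q_N$ is the intersection form. For an immersion $f\colon N\to M$ there is a canonical identification $f^*q_M\simeq q_N+u_f$, compatible with those of $\delta q$.
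\end{lemma}

\begin{proof}
The normal bundle $TN\otimes\sigma$ of the diagonal is equivariantly oriented, as $N$ is even-dimensional. By the Thom isomorphism the space of equivariant Thom cocycles supported on the diagonal is contractible. So there is a natural such cocycle $u_N$, and it restricts to $e(TN\otimes\sigma)$ on the diagonal.

The restriction of $u_N$ to $N\vee N$ is supported at $(*,*)$. It is therefore pulled back from a fixed cocycle on $H^+\vee H^+$, where $H$ is an open half-ball in the collar containing $*$. The one-point compactification $H^+$ is contractible, so this restriction is naturally identified with the constant $e(\R^{2n}\otimes\sigma)$. Subtracting the constant from $u_N$ defines $q_N$. For the last claim, $(f\times f)^{-1}(\Delta)$ is the disjoint union of $\Delta$ and the double point set.
\end{proof}

\subsection{Maps of forms}

Fix a handlebody $N_0$ with form $(E,\lambda,\alpha)$, and view $\lambda$ as a point of $\Omega^\infty\QF(K(E,n))$. The space $A$ of the introduction is the pullback of $\varepsilon$ and $\delta\lambda$. Given a pointed map $y\colon N\to K(E,n)$ and a path $q_N\simeq y^*\lambda$, applying $\delta$ gives a lift $N\to A$ of the Gauss map. For $N_0$ there is a canonical such pair. We factor the resulting map as $N_0\to B\to A$, where the first map is $n$-connected and the second is injective on $\pi_n$ and bijective above. Then $B$ is $(n-1)$-connected with $\pi_nB=E$. Write $\theta\colon B\to\B\SO(2n)$.

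For a body $N$ with a $\theta$-structure, the point $q_N-y^*\lambda$ comes with a trivialisation of its image under $\delta$. It thus defines a point $o_N\in\Omega^\infty\LL(N)$.

\begin{definition}\label{defF}
Let $F(N)$ be the space of $\theta$-structures on $N$ together with a path from $o_N$ to $0$. Equivalently, it is the space of triples consisting of a pointed map $y\colon N\to K(E,n)$, a path $q_N\simeq y^*\lambda$, and a pointed lift to $B$ of the resulting map $N\to A$.
\end{definition}

\begin{proposition}\label{isom}
For a handlebody $N$, the space $F(N)$ is the set of isometries $H_n(N)\to E$.
\end{proposition}

\begin{proof}
The first two entries of a triple amount to a homomorphism $y\colon H_n(N)\to E$ preserving $\lambda$. The space of lifts to $B$ is contractible if $\pi_nN\to\pi_nA$ lands in $\pi_nB$, and empty otherwise. Both this condition and the preservation of $\alpha$ can be tested on a basis. So we may assume that $N$ is a disc bundle over a sphere $x$.

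If $\alpha(yx)=\alpha(x)$, a tubular neighbourhood of a sphere representing $yx$ gives a morphism $N\to N_0$ inducing $y$. Pull back the canonical point of $F(N_0)$ along it.

Conversely, take a point of $F(N)$. Its $\theta$-structure lifts along the $n$-connected map $N_0\to B$, so by Smale--Hirsch theory it is induced by an immersion $f\colon N\to N_0$. Lemma \ref{form} gives $u_f=0$ in $\pi_0\LL(S^n)$. This group is the top compactly supported cohomology of the space of unordered pairs in $\R^n$. It is $\Z$ or $\Z/2$ according as $n$ is even or odd, and $u_f$ is the self-intersection number of the immersed sphere. By Whitney's theorem the sphere is regularly homotopic to an embedding, whence $\alpha(x)=\alpha(yx)$.
\end{proof}

\begin{example}\label{discs}
Let $D_k$ be the disjoint union of the body $D^{2n}$ with $k$ further discs, and define the $\Sigma_k$-space
\[\Gra_k=F(D_k)_{\mathrm h\SO(2n)^k}.\]
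We have $\theta(D_k)_{\mathrm h\SO(2n)^k}\simeq B^k$. The spectrum $\LL(D_k)$ is a product of copies of $\Sigma^{2n}H\Z$, one for each unordered pair $\{i,j\}$, and the corresponding component of $o$ has class $-\lambda(y_i,y_j)$. This gives the description in the introduction. The maps $\Gra_k\to\Gra_{k+1}$ are induced by embedding a further disc into the first component of $D_k$.

For any structure $F'$ we let $\D(F')$ be the telescope of $\coprod_kF'(D_k)_{\mathrm h(\SO(2n)\wr\Sigma_k)}$ under these maps. Thus $\D(F)\simeq\Z\times\colim_k(\Gra_k)_{\mathrm h\Sigma_k}$.
\end{example}

\subsection{Extension over handles}

\begin{lemma}\label{extend}
Let $N$ be a short body and $\xi\in F(N)$.
\begin{enumerate}
\item Let $h_1,\dots,h_r$ be disjoint $n$-handles attached to $\df N$, and let $\xi$ be extended over each $N\cup h_i$. Then the space of common extensions is empty or contractible. It is non-empty if and only if certain integers $\ell(h_i,h_j)$, $i<j$, vanish. These depend only on the two handles with their extensions, and are locally constant.
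\item An isotopy of $h_i$, along which the extension is transported and in which the attaching sphere crosses that of $h_j$ once, changes $\ell(h_i,h_j)$ by the sign of the crossing.
\item Write $N=N'\cup c_1\cup\dots\cup c_m$, where $N'$ has only $(n-1)$-handles and the $c_j$ are disjoint $n$-handles. Let $h$ be a further $n$-handle on $N'$ over which the $\theta$-structure is extended. Then $\xi$ extends over $h$ after a regular homotopy of its attaching map in $\df N'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the $\theta$-structures glue uniquely. Replace all bodies by their spines. The part of the symmetric square not covered by the squares of the $N\cup h_i$ consists of the $2n$-cells $h_i\times h_j$, $i<j$. A nullhomotopy of a $2n$-cocycle extends over a $2n$-cell if and only if an integer vanishes, and then the space of extensions is contractible.

For (2) and (3), let $h'$ arise from a handle $h$ by a regular homotopy of the attaching map. Place the trace of the homotopy in a collar, and prolong the other handles through that collar. This gives an immersion $f$ of the body with $h'$ into the body with $h$. It is a homotopy equivalence, and the double points of the cores are the crossings of the homotopy. By Lemma \ref{form} the obstruction changes by $u_f$, which counts these crossings. This proves (2).

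In (3) the obstruction lies in the $2n$-th cohomology of the symmetric square of the spine of $N\cup h$, relative to the diagonal, the wedge and the square of $N$. This is the top dimension. So the group is generated by the classes of one point in each connected top stratum, and these strata are the $h\times c_j$ and $(h\times h\setminus\Delta)/\Ct$. Finger moves of the attaching sphere through that of $c_j$, or through itself, realise each generator with either sign.
\end{proof}

\section{Parametrised surgery}\label{s4}

Here we construct the semi-cubical moduli spaces and prove the first half of Theorem \ref{C}.

\subsection{Semi-cubical moduli spaces}\label{cubical}

A semi-cubical space $Y$ has spaces $Y_k$ and face maps $d_i^0,d_i^1\colon Y_k\to Y_{k-1}$ for $1\leq i\leq k$. Its realisation $|Y|$ is glued from the $Y_k\times[0,1]^k$, and we call the cube coordinates \emph{weights}. Let $J$ be the realisation of the terminal semi-cubical space, and put
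\[Y^\flat=\mathrm{fib}(|Y|\to J).\]
This is the colimit of the products of $Y_k$ with the space of paths in $J$ from the $k$-cube to the vertex. We use three standard properties.
\begin{enumerate}
\item[(i)] The functor $(-)^\flat$ preserves colimits and levelwise homology equivalences.
\item[(ii)] If all face maps are equivalences, or all are homology equivalences, then the same holds for $Y_0\to Y^\flat$, see \cite{MS}.
\item[(iii)] If all face maps of $G$ and $G'$ are equivalences, then $(Y\times_GG')^\flat\simeq Y^\flat\times_{G^\flat}G'^\flat$.
\end{enumerate}

Fix an open arc in the boundary of the base disc. A \emph{site} in a body $N$ consists of a handle and a tether. The handle is an embedding $D^n\times D^n\subset N$ meeting $\partial N$ in $D^n\times S^{n-1}\subset\df N$. The tether is a framed arc in $\df N$ from a point of the fixed arc, its \emph{foot}, to the base point of $S^{n-1}\times S^{n-1}$, with standard framing at both ends. A regular neighbourhood $U$ of a site in $N^\circ$ is a half-ball, which we call a \emph{finger}. Put $U_1=U\cap N$, and let $U_0\subset U_1$ be the complement of the handle. Up to contractible choice the triple $U_0\subset U_1\subset U$ is identified with a standard model.

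\begin{definition}
For a structure $F'$, let $\Y_k(F')$ be the moduli space of short bodies with an $F'$-structure and $k$ disjoint sites, ordered by their feet. The face $d_i^1$ forgets the $i$-th site, and $d_i^0$ also removes its handle. Removing all handles gives the \emph{initial body}, and removing none gives the \emph{terminal body}.

Let $\Y^\lo(F')$ consist of the cubes whose terminal body has $H^n=0$, and hence is homotopy equivalent to a wedge of $(n-1)$-spheres. For $F'$ as in Theorem \ref{C}, let $\Y^\hi(F')$ consist of the cubes whose initial body $N$ is a handlebody with $\pi_nN\to\pi_nB$ onto.
\end{definition}

Both conditions are preserved by all face maps. By Proposition \ref{isom} and Wall's classification,
\begin{equation}\label{vertices}
\Y_0^\hi(F)\simeq\coprod_g\B\Tor(N_0\natural V_g).
\end{equation}

\begin{lemma}\label{invertible}
Boundary connected sum with $V_1$, with $y$ extended by zero, induces a self-equivalence of $\Y^\hi(F)^\flat$. For a tangential structure $\theta$, sum with any handlebody with $\theta$-structure induces a self-equivalence of $\Y^\hi(\theta)^\flat$.
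\end{lemma}

\begin{proof}
Make the new handles into sites whose feet come after all others, and let their weight run from $0$ to $1$. This is a homotopy from the identity of $|\Y^\hi|$ to the map in question. That map lies over $J$, so it is an equivalence on fibres.
\end{proof}

\subsection{The surgery argument}

Let $Y'\subseteq Y$ be a semi-cubical union of components, such that $x\in Y'$ whenever some $d_i^0x\in Y'$. For $x\in Y_k$ define the \emph{surgery complex} $\SC(x)$ as follows. A $p$-simplex consists of a cube $x'$, disjoint non-empty sets $S_0,\dots,S_p$ of its coordinates, and a path to $x$ from the result of applying $d^0$ to all $S_i$. We require each $S_i$ to be \emph{sufficient}: applying $d^1$ to $S_i$ and $d^0$ to the other $S_j$ gives a cube in $Y'$. The $i$-th face applies $d^0$ to $S_i$.

\begin{lemma}\label{surgery}
If $|\SC(x)|$ is contractible for all $x$, then $Y'^\flat\to Y^\flat$ is an equivalence. The same holds with $d^0$ and $d^1$ interchanged.
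\end{lemma}

\begin{proof}
The tuples $(x',S_0,\dots,S_p)$ with $k$ unmarked coordinates form a space $X_{k,p}$, semi-cubical in $k$ and semi-simplicial in $p$. Let $X'$ be the part over $Y'$. By hypothesis the augmentation $(|X|,|X'|)\to(|Y|,|Y'|)$ is an equivalence of pairs. For $(t_0,\dots,t_p)\in\Delta^p$ and $r\in[0,1]$, give the coordinates in $S_i$ the weight $rt_i/\max_jt_j$. This is a homotopy of maps of pairs starting at the augmentation. At $r=1$ some $S_i$ has weight $1$, so the image lies in $|Y'|$. Hence $|Y'|\to|Y|$ is an equivalence.
\end{proof}

Contractibility will always be checked with the next lemma. Its proof is the discretisation argument of \cite{GRW18}.

\begin{lemma}\label{criterion}
Let $V$ be a Hausdorff space and let $X_p\subseteq V^{p+1}$ be open subsets forming a semi-simplicial space. For a possibly empty simplex $\rho$, let $\mathrm{Lk}(\rho)$ be the semi-simplicial \emph{set} of those $\tau$ for which $(\rho,\tau)$ is a simplex. Suppose that for every $\rho$ and every finite $K\subseteq\mathrm{Lk}(\rho)$ there are vertices $v'$, one for each vertex $v$ of $K$, and a vertex $w$ of $\mathrm{Lk}(\rho)$, such that
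\[(v_0,\dots,v_i,v_i',\dots,v_p')\quad\text{and}\quad(v_0',\dots,v_p',w)\]
lie in $\mathrm{Lk}(\rho)$ for all $(v_0,\dots,v_p)\in K$ and all $i$. Then $|X|$ is weakly contractible.
\end{lemma}

\begin{proof}
The first simplices give a homotopy from the inclusion of $K$ to the map $v\mapsto v'$, and the second cone that map off. So every $|\mathrm{Lk}(\rho)|$ is contractible.

Let $T_{p,q}$ be the set $X_{p+q+1}$, with the first $p+1$ entries topologised and the others discrete. By openness $|T_{p,\bullet}|\to X_p$ is a Serre microfibration \cite[Section 2]{GRW18}. Its fibres are contractible, so it is a weak equivalence \cite[Lemma 2.2]{Wei}. Hence so is the projection $|T|\to|X|$ to the first entries. Along the join coordinate this is homotopic to the projection to the last entries, which factors through $|\mathrm{Lk}(\emptyset)|$.
\end{proof}

\subsection{Cutting and attaching handles}

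\begin{proposition}\label{cut}
For every structure $F'$, the map $\Y^\lo(F')^\flat\to\Y(F')^\flat$ is an equivalence.
\end{proposition}

\begin{proof}
We use Lemma \ref{surgery} with $d^0$ and $d^1$ interchanged. Let a cube with terminal body $N$ be given. A vertex of its surgery complex is a non-empty finite system of further disjoint sites in $N$ whose cocores generate $H_n(N,\df N)\cong H^n(N)$. A simplex is a tuple of disjoint systems.

Given $\rho$ and $K$ as in Lemma \ref{criterion}, let $v'$ be a close parallel copy of $v$, with all cocores and tethers in general position. Start from a non-empty family of disjoint cocores generating $H^n(N)$, taken from a handle decomposition. They meet the cocores of the original sites, of $\rho$ and of the $v'$ in finitely many points. Pipe each such point off the boundary along an arc in the cocore that is met. Since $n\geq3$, the arcs can be chosen disjoint and away from all other intersection points. The new cocores then miss all those listed, and we push them off the handles of the original sites and of $\rho$. Choose tethers in general position. Sufficiently thin thickenings define the $v'$ and the vertex $w$.
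\end{proof}

\begin{proposition}\label{attach}
For $F'$ as in Theorem \ref{C}, the map $\Y^\hi(F')^\flat\to\Y(F')^\flat$ is an equivalence.
\end{proposition}

\begin{proof}
We treat $F'=F$. For a tangential structure the obstructions below are absent. Let a cube with initial body $N$ and terminal body $N^+$ be given. A vertex of its surgery complex is a non-empty finite system of tethered $n$-handles, attached away from the sites, with an extension of the structure from $N^+$. It is required that attaching the system to $N$ makes the map to $B$ $n$-connected.

By Lemma \ref{extend}(1), a simplex is a tuple of disjoint systems such that $\ell$ vanishes on all pairs of handles from different systems. Realise the space of vertices as a fibre bundle with CW fibres over the space of systems. Then this condition is open, and we can apply Lemma \ref{criterion}.

Given $\rho$ and $K$, let $v'$ be a thin parallel copy of $v$. We choose these so that the attaching regions and tethers of all the $v'$ are disjoint, which is possible as the attaching spheres have dimension $n-1$ in a $(2n-1)$-manifold. The body $N^+\cup v\cup v'$ embeds in a slight thickening of $N^+\cup v$, and we give it the induced structure. Then $v'$ is compatible with $v$, and with $\rho$, $u$ and $u'$ for every neighbour $u$ of $v$ in $K$.

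To find $w$, write $N^+$ as a body $N'$ with only $(n-1)$-handles, together with disjoint $n$-handles which include those of the sites. Represent generators of $\pi_{n-1}N'$ by embedded spheres in $\df N'$. Add trivial spheres, one for each member of a non-empty finite generating set of $\pi_nB$. Choose nullhomotopies in $B$, which for the trivial spheres represent these generators. As $\pi_{n-1}\SO(n)\to\pi_{n-1}\SO(2n)$ is onto, the spheres can be framed so that the $\theta$-structure extends accordingly over the handles.

Apply Lemma \ref{extend}(3) to these handles one after another. This extends the $F$-structure without changing the homotopy type over $B$, so after choosing tethers we have a vertex $w$. Isotope it off $\rho$ and all the $v'$. Their attaching regions are disjoint from each other, so a handle of $w$ can be moved across any one of them without crossing the rest. By Lemma \ref{extend}(2) we can therefore make all the numbers $\ell$ between $w$ and these systems vanish.
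\end{proof}

\section{Stable homological stability}\label{s5}

The goal of this section is to show that the face maps of $\Y^\hi(F)$ become homology equivalences after stabilisation. We do so by a simultaneous induction for two dual operations.

\subsection{Caps and slits}

Let $T$ be a compact connected $(2n-1)$-manifold with non-empty connected boundary. Let $\M(T)$ be the moduli space of compact connected $2n$-manifolds $N$ with an embedding $T\subset\partial N$ whose complement $W$ is connected, and with a homomorphism $y\colon H_n(N,T)\to E$. Boundary connected sum with $V_1$, formed next to $\partial T$ and with $y$ extended by zero, defines a self-map $s$. Write $\M(T)_\infty$ for its telescope. There are maps
\[a\colon\M(T)\to\M(T\natural(S^{n-1}\times D^n)),\qquad b\colon\M(T)\to\M(T\natural(S^n\times D^{n-1})),\]
which commute with $s$. The map $a$ adds to $T$ a standard unknot in a collar of $\partial T$ in $W$, and lets $y$ vanish on its spanning disc. The map $b$ forms the sum with $V_1$ and adds the product of $S^n$ with a hemisphere of $S^{n-1}$ to $T$. Forgetting the new part of $T$ turns $a$ into the identity and $b$ into $s$. So on telescopes both are split injective.

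Let $t$ range over a fixed open arc in $S^{n-1}$, respectively $S^n$. A \emph{cap} in an object of $\M(T\natural(S^{n-1}\times D^n))$ is a framed $n$-disc in $W$ which bounds $S^{n-1}\times\{t\}$ with its standard framing, and on which $y$ vanishes. A \emph{slit} in an object of $\M(T\natural(S^n\times D^{n-1}))$ is a framed $n$-disc in $N$ whose boundary is the union of $\{t\}\times D^{n-1}$ and an $(n-1)$-disc in $W$.

We \emph{use up} a cap by adding a neighbourhood of it to the fixed part of the boundary. We use up a slit by cutting $N$ along it and adding the new boundary to the fixed part. The first operation attaches an $n$-handle to the fixed part, and the second removes one. In both cases the fixed part becomes $T$. By isotopy extension, the moduli space of objects with a cap, or with a slit, is therefore $\M(T)$. Forgetting the disc is the map $a$, respectively $b$.

A \emph{dual} of a cap is an embedded $n$-disc in $N$ whose boundary lies in $W$ and meets the cap transversely in one point. A \emph{dual} of a slit is a framed $n$-sphere in $W$ on which $y$ vanishes and which meets the boundary of the slit transversely in one point.

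\begin{definition}
Let $N$ lie in the image of $a$, respectively $b$, and let $N_\infty$ be the union of its stabilisations. Let $X_p$ be the space of tuples $(v_0,\dots,v_p)$ of disjoint caps, respectively slits, in $N_\infty$ with parameters $t_0<\dots<t_p$, such that each $v_i$ with $i\geq1$ has a dual missing $v_0,\dots,v_{i-1}$.
\end{definition}

These are open conditions and are preserved by deleting entries. To separate caps we need a version of Norman's trick \cite{Nor} for circles of intersection.

\begin{lemma}\label{norman}
Let $R$ and $w$ be framed $n$-dimensional submanifolds of a $(2n-1)$-manifold, closed as subsets, which meet transversely in a closed $1$-manifold $C$. Suppose that $R$ is simply connected, and that a framed $(n-1)$-sphere $S$ misses $w$ and meets $R$ transversely in one point. Then $w$ can be re-embedded, with a framing, so as to miss $R$. The change takes place in a given neighbourhood of $R\cup S$.
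\end{lemma}

\begin{proof}
Choose a ball $\beta\subset R$ around $R\cap S$, and a compact connected $R_0\subset R$ containing $\beta$ and $C$ in which the components of $C$ are nullhomotopic. Thicken $R_0\cup S$ to a plumbing
\[(R_0\times D^{n-1})\cup(\beta\times S^{n-1}),\]
where $D^{n-1}\subset S^{n-1}$ is a polar disc of radius $\epsilon$, such that $w$ meets it in $C\times D^{n-1}$. The rotations $\mathrm O(n-1)$ about the poles act with quotient
\[(R_0\times[0,\epsilon])\cup(\beta\times[0,\pi]).\]
In this quotient replace $C\times[0,\epsilon]$ by a family of annuli which agrees with it near $C\times\{\epsilon\}$, avoids level $0$, and ends orthogonally on level $\pi$. Such annuli exist because $C$ is nullhomotopic, and they can be embedded because $n+1\geq5$. Their preimage is again a copy of $C\times D^{n-1}$, and it misses $R$. After a homotopy the framing of $w$ on the old copy is pulled back from $C$. It then extends along the annuli.
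\end{proof}

\begin{proposition}\label{resolution}
In both cases $|X|$ is weakly contractible.
\end{proposition}

\begin{proof}
Let $\rho$ and $K$ be as in Lemma \ref{criterion}. Choose distinct summands $V_1$ of $N_\infty$, missed by all the given discs, one for each vertex of $K$ and one more. Each has a sphere $S^n\times\{\mathrm{pt}\}$ in its boundary and a cocore $\{\mathrm{pt}\}\times D^n$.

Let $v'$ be a close parallel copy of $v$ with slightly larger parameter, summed along an arc in $W$ with the sphere (for a cap) or the cocore (for a slit) of its summand. Then the cocore, respectively the sphere, is a dual of $v'$ which misses all other discs. We choose the new parameters distinct and everything in general position. In particular the arcs miss all discs. So the first family of tuples in Lemma \ref{criterion} consists of simplices.

For $w$, start with a parallel copy of the last entry of $\rho$, or with any vertex if $\rho$ is empty. Move its parameter beyond all others, avoiding $\rho$, and sum it with the remaining summand as before. It remains to make $w$ disjoint from the $v'$, away from $\rho$ and from the dual of $w$.

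Slits meet in points. We pipe each point off along an arc in $v'$ ending in $W$ and missing the other discs. Caps meet in circles, and no three have a common point. For each $v'$ in turn we apply Lemma \ref{norman} in the complement of $\rho$ and the other pushed caps, with $S$ the boundary of the dual of $v'$. Here $R$ is an $n$-disc with circles removed, which is simply connected as $n\geq4$. The class of $w$ changes by a cycle in the plumbing. That lies in a neighbourhood of $v'\cup S\simeq S^{n-1}$, so the cycle is nullhomologous and $y$ still vanishes on $w$.
\end{proof}

\subsection{The stability theorem}

\begin{theorem}\label{stability}
For every $T$, the maps $a$ and $b$ take each component of $\M(T)_\infty$ to a component of the target by a homology equivalence.
\end{theorem}

\begin{proof}
Assume that both maps induce isomorphisms below degree $q$, for all $T$ and all components. As they are split injective, it suffices to prove surjectivity in degree $q$. Consider $a$, and write the target component as $\B G$, with $G$ the group of compactly supported automorphisms of $N_\infty$. By Proposition \ref{resolution} the spaces $Z_p=(X_p)_{\mathrm hG}$ form a semi-simplicial resolution of $\B G$. The augmentation $Z_0\to\B G$ is the map under study.

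Using up all caps identifies $Z_p$ with a union of components of $\M(T_p)_\infty$, where $T_0=T$. For $p\geq1$ the last cap is attached along a trivial sphere, so $T_p=T_{p-1}\natural(S^n\times D^{n-1})$. A dual of the last cap is a slit for this summand. Hence every component of $Z_p$ is hit by $b$. The composite of $b$ with the last face map is $s$, which is a homology equivalence of $\M(T_{p-1})_\infty$. It follows by induction on $p$ that $Z_p$ is connected, and from the hypothesis on $b$ that the last face map is an isomorphism below degree $q$.

Thus all augmentations $Z_p\to\B G$ are isomorphisms below degree $q$. In the spectral sequence $E^1_{p,j}=H_j(Z_p)\Rightarrow H_{p+j}(\B G)$, the rows with $j<q$ are therefore those of constant semi-simplicial groups. So $E^2_{p,j}=0$ for $p>0$ and $j<q$, and $H_q(Z_0)\to H_q(\B G)$ is onto.

For $b$ the roles are interchanged. Cutting along a further slit gives $T_p=T_{p-1}\natural(S^{n-1}\times D^n)$, and what remains of its dual is a cap for this summand. The composite of $a$ with the last face map attaches a handle along a standard unknot, so it is $s$. The rest of the argument is the same.
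\end{proof}

\begin{corollary}\label{completion}
The map $\Z\times\colim_g\B\Tor(N_0\natural V_g)\to\Y^\hi(F)^\flat$ given by \eqref{vertices} and Lemma \ref{invertible} is a homology equivalence.
\end{corollary}

\begin{proof}
Let $N\subset N^+$ be the initial and terminal bodies of a $k$-cube. Let $T^k\subset\partial N$ be a neighbourhood of the base disc, the tethers and the attaching regions. Then $T^k=\natural^k(S^{n-1}\times D^n)$ and $H_n(N,T^k)=H_n(N^+)$. So $\Y_k^\hi(F)$ is a union of components of $\M(T^k)$, by Proposition \ref{isom}. Inserting a trivial site in position $i$ is a map $a_i\colon\Y^\hi_{k-1}\to\Y^\hi_k$ of type $a$, with $d_i^0a_i\simeq\mathrm{id}$ and $d_i^1a_i\simeq s$.

We claim that $a_i$ hits every component. As $y$ is onto on $H_n(N)$, we can slide the $i$-th handle over those of $N$ until it is attached to the $0$-handle and represents a class in $\ker y$. Since $y$ is an isometry, this class is orthogonal to everything and has $\alpha=0$. By the classification of framed links, the attaching sphere is then a split unknot with trivial framing. So it has a cap, which misses the tethers by general position. This proves the claim.

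By Theorem \ref{stability}, all $a_i$, and hence all face maps, are homology equivalences on the telescopes of $s$. Now apply (i) and (ii) of Section \ref{cubical} and Lemma \ref{invertible}.
\end{proof}

\section{Comparison with discs}\label{s6}

We turn to the second half of Theorem \ref{C}. We construct a comparison map for all structures, show that it is an equivalence for tangential ones, and then pass to $F$.

\subsection{Scanning}\label{scan}

Let $\Sub(M)$ be the value of $\Y$ on the presheaf represented by $M$. Its cubes are short bodies $N\subset M^\circ$ with sites. Up to contractible choice, such an $N$ determines a section $s_N\in\Gamma(M)$. It is $0$ inside $N$ and $\infty$ outside, and across $\df N$ it runs through the outward normal ray.

Let $\Gamma_k(M)$ be the space of $k$ disjoint fingers in $M^\circ$, together with a section which equals $s_{U_1}$ on each of them. The face $d_i^1$ forgets a finger, and $d_i^0$ first overwrites the section on it by $s_{U_0}$. The space of $k$ disjoint fingers is contractible. So is the space of sections on a finger with prescribed values on its flat face. Hence all face maps are equivalences, and we obtain a natural map
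\[\Sub(M)^\flat\longrightarrow\Gamma_\bullet(M)^\flat\simeq\Gamma(M).\]

Write $\otimes$ for the coend over $\Bod$, and $\otimes_c$ for the coend over connected bodies. By the Yoneda lemma $\Y(F')\simeq F'\otimes_c\Sub$ and $\D(F')\simeq F'\otimes C_\infty$. This gives maps
\begin{equation}\label{zigzag}
\Y^\lo(F')^\flat\longrightarrow F'\otimes_c\Gamma\longleftarrow F'\otimes_cC_\infty\longrightarrow\D(F'),
\end{equation}
of which the middle one is a homology equivalence by McDuff's theorem. The same coends make sense for a presheaf $\X$ of spectra. Putting $\K(\X)=\X\otimes_c\Sigma^\infty_+(\Sub^\lo)^\flat$, we obtain a natural transformation
\[\kappa\colon\K(\X)\longrightarrow\D(\X)\]
of colimit preserving functors. On $\Sigma^\infty_+F'$ it is the map induced by \eqref{zigzag}.

For a tangential structure $\theta$ we can continue to a Thom spectrum. Embed $M^\circ$ in a half-space $\R^q_+$, with $q$ tending to infinity, so that each finger is cut out by a standard half-ball. Make the $\theta$-structure $l\colon M\to B$ standard on the fingers. These are contractible choices. A section $s$ gives the map
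\[\R^q_+\longrightarrow S^q\wedge B_+,\qquad x+v\longmapsto(s(x)+v,\,l(x)),\]
where $x\in M^\circ$, $v$ is a rescaled normal vector, and the complement of the tubular neighbourhood goes to the base point. For $s=s_N$ this is the Pontryagin--Thom map of $N$ with free boundary.

Let $G'_k$ be the space of $k$ feet together with a compactly supported map as above, standard on the boundary and on the $k$ half-balls. Define faces as for $\Gamma_\bullet$. They are equivalences, and $G'^\flat\simeq\Omega^\infty\Sigma^\infty_+B$. Define $G_k$ in the same way from the Thom spaces of $\MT\theta'$. The map $G'\to G$ induced by \eqref{genauer} collapses the zero section. It therefore takes the map associated with $s_N$ to the Pontryagin--Thom map of $\df N$.

\subsection{Tangential structures}

\begin{theorem}\label{tangential}
Let $\theta$ be a tangential structure as in Theorem \ref{C}. Then $\Y^\hi(\theta)^\flat\to\Omega^\infty\Sigma^\infty_+B$ is a homology equivalence, and $\kappa$ is an equivalence on $\Sigma^\infty_+\theta$.
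\end{theorem}

We first treat the boundary. For $P\in\C$ let $Z_k(P)$ be the space of morphisms $D^{2n-2}\to P$ with $k$ disjoint copies of the free boundary of $U_1$. These carry the standard $\theta'$-structure, and their feet lie on a fixed line in the cylindrical part of the boundary. The face $d_i^1$ forgets a copy, and $d_i^0$ replaces it by the free boundary of $U_0$. Let $G_k(P)$ be the variant of $G_k$ whose boundary condition at the outgoing end is the Pontryagin--Thom map of $P$. Both are functors on $\C$, and $G(D^{2n-2})=G$.

\begin{lemma}\label{boundary}
The map $Z(P)^\flat\to G(P)^\flat$ is an equivalence.
\end{lemma}

\begin{proof}
Remove from a morphism a regular neighbourhood of the incoming disc, the tethers and the $k$ framed $(n-1)$-spheres. This does not affect $(n-2)$-connectivity. So $Z_k$ is corepresented by an object $P_k$, a punctured sum of $k$ copies of $S^{n-1}\times S^{n-1}$. The map $Z_k(P)\to G_k(P)$ becomes the map from $\C(P_k,P)$ to the space of paths from $P_k$ to $P$ in $\Omega^{\infty-1}\MT\theta'$. By Theorem \ref{cobcat} it is the universal map from $Z_k$ to a functor inverting all morphisms. This property passes to colimits. It thus suffices to show that $P\mapsto|Z(P)|$ inverts all morphisms.

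Let $W\colon P\to P'$ be a morphism. Regard $W\times[0,1]$ as a $\theta$-bordism, relative to the boundary, from the cylinder $P\times[0,1]$ to the composite $\overline W\circ W$. Here $\overline W$ and the cylinder carry the induced structures. They end at a copy of $P$ whose structure may be different, but the cylinder is in any case an isomorphism of $\C$.

As $B$ is $(n-1)$-connected, interior surgery makes the bordism $(n-1)$-connected. It is then $(n-1)$-connected relative to both ends, so it consists of $n$-handles only. Tether these and make their $\theta$-structures standard. Letting their weights run from $0$ to $1$ gives a homotopy between the maps induced on $|Z(P)|$ by the cylinder and by $\overline W\circ W$. So the latter is an equivalence. The same argument applied to $\overline W$ shows that $\overline W$, and hence $W$, induces an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tangential}]
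Put $Z=Z(D^{2n-2})$. Passing to the free boundary gives a map of semi-cubical spaces
\begin{equation}\label{square}
\Y^\hi(\theta)\longrightarrow Z\times_GG'.
\end{equation}
Consider its fibres over a point of $Z_k$. Let $P$ be the closed manifold obtained by applying all faces $d^0$ and adding the base disc. The left hand fibre is the space of initial bodies, which is $\mathcal N(P)$. By \eqref{genauer}, the right hand fibre is the space of paths from $\emptyset$ to $P$ in $\Omega^{\infty-1}\MT\theta$.

Let $t$ be boundary connected sum with a punctured $S^n\times S^n$ carrying a standard $\theta$-structure. It acts on both sides of \eqref{square}. It is an equivalence on $G$ and $G'$, and also on $Z$, where it is composition with a cylinder. By Theorem \ref{nullb}, the map \eqref{square} is a levelwise homology equivalence on the telescopes of $t$. By Lemma \ref{invertible} it therefore induces a homology equivalence
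\[\Y^\hi(\theta)^\flat\longrightarrow Z^\flat\times_{G^\flat}G'^\flat,\]
and by Lemma \ref{boundary} the target is $G'^\flat\simeq\Omega^\infty\Sigma^\infty_+B$.

The Pontryagin--Thom map is defined on all of $\Y(\theta)^\flat$. By Propositions \ref{cut} and \ref{attach} it is thus a homology equivalence on $\Y^\lo(\theta)^\flat$ as well. The formula in Section \ref{scan} maps all four terms of \eqref{zigzag} compatibly to $\Omega^\infty\Sigma^\infty_+B$. On $\D(\theta)\simeq\Z\times\colim_k(B^k)_{\mathrm h\Sigma_k}$ it is Segal's homology equivalence. Hence $\kappa$ is an equivalence.
\end{proof}

\subsection{Hermitian structures}

\begin{theorem}\label{hermitian}
The map $\kappa$ is an equivalence on $\Sigma^\infty_+F$.
\end{theorem}

\begin{proof}
Let $\theta$ be the tangential structure underlying $F$. A presheaf $\X$ of spectra on bodies with $\theta$-structure gives a presheaf on $\Bod$, by taking the colimit over all $\theta$-structures. Call $\X$ \emph{good} if $\kappa$ is an equivalence on that presheaf. Good presheaves are closed under colimits, shifts and retracts.

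The spectra $\K$ and $\D$ are colimits of values on bodies of homotopy dimension at most $n-1$. This gives one more closure property:
\begin{itemize}
\item[$(*)$] If $\X$ maps to good presheaves $\X_j$, and the fibre of $\X\to\X_j$ is $j$-connected on all bodies of homotopy dimension at most $n-1$, then $\X$ is good.
\end{itemize}

Apply Theorem \ref{tangential} to $B\times S^{j_1}\times\dots\times S^{j_r}$ with all $j_i>n$. Passing to a retract, we find that
\[N\longmapsto\Sigma^\infty\Map_*(N,S^{j_1})\wedge\dots\wedge\Sigma^\infty\Map_*(N,S^{j_r})\]
is good. By the Freudenthal theorem, $\colim_j\Sigma^{-j}\Sigma^\infty\Map_*(N,S^j)$ is the reduced Spanier--Whitehead dual $\mathbb DN$. So $N\mapsto(\mathbb DN)^{\wedge r}$ is good for all $r\geq0$. Let $\mathcal P$ be the class of presheaves generated by these under colimits and shifts. It consists of good presheaves and is closed under smash products.

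The pointed $\Ct$-space $(N\wedge N)/\Delta$ is finite and free. The norm map therefore gives a natural equivalence
\[\LL(N)\simeq\Sigma^{2n}\big(H\Z\wedge\mathrm{fib}(\mathbb DN\wedge\mathbb DN\to\mathbb DN)\big)_{\mathrm h\Ct},\]
so $\LL\in\mathcal P$. If $N$ has homotopy dimension at most $n-1$, its symmetric square has homotopy dimension at most $2n-2$. Then $\LL(N)$ is simply connected. This is the reason for passing from $\Y^\hi$ to $\Y^\lo$.

The Goodwillie tower of $\Sigma^\infty\Omega^\infty(\LL^{\oplus j})$ has layers in $\mathcal P$. By $(*)$ this presheaf is good, and so is its retract $(\Sigma^\infty\Omega^\infty\LL)^{\wedge j}$. Up to shifts, these retracts are the layers of the cobar tower for the space $\Pi(N)$ of paths from $o_N$ to $0$ in $\Omega^\infty\LL(N)$. By $(*)$ again $\Sigma^\infty_+\Pi$ is good. Its colimit over the $\theta$-structures is $\Sigma^\infty_+F$.
\end{proof}

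\section{Applications}\label{s7}

It remains to assemble the results of the previous sections and to carry out the rational calculation.

\subsection{Integral homology}

\begin{proof}[Proof of Theorem \ref{C}]
The first assertion is Propositions \ref{cut} and \ref{attach}. After localisation at integral homology the middle map of \eqref{zigzag} is invertible. The resulting composite is a homology equivalence by Theorems \ref{tangential} and \ref{hermitian}, and hence an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Combine Corollary \ref{completion}, Theorem \ref{C} and Example \ref{discs}, and restrict to one component.
\end{proof}

By naturality of \eqref{zigzag} for $F\to\theta$, the projections $\Gra_k\to B^k$ correspond under Theorem \ref{B} to the Pontryagin--Thom map into $\Omega^\infty_0\Sigma^\infty_+B$. Their fibres are $(2n-2)$-connected, so that map is a homology isomorphism below degree $2n-1$.

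\subsection{Rational cohomology}

\begin{proof}[Proof of Theorem \ref{A}]
Take $N_0=D^{2n}$, so that $E=0$ and $B$ is the $n$-connected cover of the fibre of $\varepsilon$. The unit component of $\Map(\B\Ct,K(\Z,2n))$ is rationally $K(\Q,2n)$, and $\varepsilon$ is rationally the Euler class. Hence
\[H^*(B;\Q)=\Q[p_i\mid n/4<i<n].\]
The fibration defining $\Gra_k$ is trivial, so
\[H^*(\Gra_k;\Q)=H^*(B;\Q)^{\otimes k}\otimes\Lambda[\omega_{ij}\mid i<j],\qquad|\omega_{ij}|=2n-1.\]
The $\omega_{ij}$ span the cohomology in degree $2n-1$, since that of $B$ is even. They are dual to the factors of $\LL(D_k)$, which $\Sigma_k$ permutes as it permutes unordered pairs. So it permutes the $\omega_{ij}=\omega_{ji}$ without signs.

Restriction along $\Gra_k\to\Gra_{k+1}$ kills the labels of positive degree at the last vertex. It also kills $\omega_{i,k+1}$, whose restriction is by naturality an odd class pulled back from $\Gra_1=B$. All other generators are preserved.

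Let $\Gamma$ be a labelled graph with ordered edges and without trivial components. Put
\[x_\Gamma=\sum_{\varphi}\ \prod_{v}\mathrm{label}(v)_{\varphi(v)}\prod_{\{v,v'\}}\omega_{\varphi(v)\varphi(v')},\]
where $\varphi$ runs through the injections of the vertex set into $\{1,\dots,k\}$ and the products run over vertices and edges. These classes are compatible as $k$ varies. They vanish unless $\Gamma$ is even. In a given degree there are finitely many $\Gamma$, and for large $k$ the even ones give a basis of the $\Sigma_k$-invariants. By Theorem \ref{B} they give a basis of $H^*(\colim_g\B\Diff(V_g);\Q)$.

Finally, $x_\Gamma x_{\Gamma'}$ equals $x_{\Gamma\sqcup\Gamma'}$ modulo graphs with fewer vertices. A graph is even if and only if all its components are even and no component of odd degree occurs twice. So the monomials in the classes of connected graphs form a basis as well.
\end{proof}

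\begin{proof}[Proof of the Corollary]
Trivalent graphs on $2r$ vertices without automorphisms, with all labels equal to $1$, give linearly independent classes in degree $3r(2n-1)$. By \cite{Bol} their number is asymptotic to
\[e^{-2}\frac{(6r)!}{(3r)!\,(2r)!\,2^{3r}\,6^{2r}},\]
which grows faster than any exponential function of $r$. On the other hand, the rational homology of a connected infinite loop space is free graded commutative on its rational homotopy. If the latter grows polynomially, the Poincar\'e series converges on the open unit disc.
\end{proof}

\end{document}
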